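\documentclass{elsart}
\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}

\newenvironment{proof}[1]{
\trivlist \item[\hskip \labelsep{\bf #1}]}{\hfill\mbox{$\Box$}
\endtrivlist}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\FF}{{\mathbb F}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\TT}{{\mathbb T}}
\newcommand{\CP}{{\mathbb{CP}}^{\infty}}
\newcommand{\HH}{{\rm H}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\id}{{\rm id}}
\newcommand{\aug}{{\mathfrak a}}

\begin{document}

\begin{frontmatter}

\title{Realizing Torsion Homotopy Types by Smooth Projective Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

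\begin{abstract}
In this paper we construct, for every connected space $Y$ with finite
homotopy groups and every $n \geq 2$, a smooth complex projective variety
$X$ of dimension $n$ together with an $n$-connected map
$X \rightarrow Y \times \CP \times \CP$. In particular, the groups
$\pi_3,\ldots,\pi_{n-1}$ of a simply connected projective $n$-fold can be
arbitrary finite abelian groups, and every simply connected finite complex
with finite reduced homology is a homotopy retract of a simply connected
projective manifold. The classical construction of Godeaux and Serre gives
an approximation of this kind when $Y$ is aspherical.
\end{abstract}

\end{frontmatter}

\section{Introduction}

Let $X$ be a smooth complex projective variety. It is a classical problem
to determine which homotopy types $X$ can have (see \cite{HW} for a recent
account, and for a $p$-complete form of the question). Over the rationals
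there are strong restrictions. Hodge theory constrains the Betti numbers
and the cup product, and by the theorem of Deligne, Griffiths, Morgan and
Sullivan \cite{DGMS} all rational Massey products of $X$ vanish. These
results are silent about torsion. They leave open whether there is any
restriction at all on the torsion part of the homotopy type of $X$, in
degrees which are small compared to its dimension.

For the fundamental group the answer has long been known. Serre
\cite{Serre}, extending a construction of Godeaux, showed that every finite
group $G$ is the fundamental group of a projective manifold. Atiyah and
Hirzebruch \cite{AH} observed that these manifolds have the homotopy type
of $BG \times \CP$ in as large a range of degrees as one wishes. Ekedahl
\cite{E09} extended the method to the classifying spaces of reductive
groups, and he also gave examples of projective manifolds with non-zero
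Massey products modulo $p$ \cite{E86}. However, classifying spaces are very
special. For example, $\pi_3(BG) = 0$ for every complex algebraic group
$G$. To our knowledge, no comparable approximation theorem was known for
spaces with prescribed finite higher homotopy groups, even for the
Eilenberg-MacLane space $K(\Z/2,3)$.

In this paper we show that, below the middle dimension, there is no
restriction. A map is called {\em $n$-connected} if it induces isomorphisms
on $\pi_i$ for $i < n$ and a surjection on $\pi_n$.

\noindent
{\bf Main Result:} Let $Y$ be a connected CW complex all of whose homotopy
groups are finite, and let $n \geq 2$. Then there exist a smooth complex
projective variety $X$ of dimension $n$ and an $n$-connected map
\[
X \longrightarrow Y \times \CP \times \CP .
\]
The statement concerns the homotopy type of $X$ and not just its homology.
In particular, $X$ is simply connected whenever $Y$ is. At least one factor
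$\CP$ is unavoidable for $n \geq 3$, because $X$ has an ample class.

Our construction has two parts. The first is group theoretic. We produce a
finite group $G$ with a subgroup $H \times C$, where $C$ is cyclic, such
that in low degrees $BH$ has the homology of $Y$, both $B(H \times C)$ and
$BG$ have the homology of $Y \times BC$, and the quotient of $G$ by the
normal closure of $C$ is $\pi_1(Y)$. These groups are built recursively.
Each step uses a highly acyclic auxiliary space to move one homotopy group
down by one degree. The idea of imitating a space by a group is due to Kan
and Thurston \cite{KT}, and the use of acyclic groups with a prescribed
center for this purpose goes back to Baumslag, Dyer and Heller \cite{BDH}.
Their groups are infinite. To stay among finite groups we use Quillen's
weight argument \cite{Quillen}, a vanishing lemma for polynomial functors
in the spirit of Betley's theorem \cite{Betley}, and Dror's acyclic tower
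\cite{Dror}.

The second part is geometric, and removes the unwanted part of the
fundamental group without leaving the projective category. It is well known
that group elements with fixed points die in the fundamental group of a
quotient \cite{Armstrong}. We let $G$ act on a weighted blow-up of a
projective space so that the conjugates of $C$ act as reflections along
pairwise disjoint divisors. The properties of $H \times C$ guarantee that
the only effect of these divisors on the homology of the quotient is to
replace $BC$ by $\CP$. Finally we take a linear section and apply the
Lefschetz theorem of Goresky and MacPherson \cite{GM}, as in Totaro's
treatment of the Godeaux-Serre construction \cite{Totaro}.

Section \ref{sec:prelim} collects the facts from algebraic topology that we
use. In Section \ref{sec:pairs} we construct the auxiliary acyclic spaces,
and in Section \ref{sec:models} the groups $G$, $H$ and $C$. Section
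\ref{sec:geo_prelim} recalls the Lefschetz theorem and weighted blow-ups.
In Section \ref{sec:main} we construct the variety $X$, prove the main
result and derive two consequences. Section \ref{sec:further} discusses
what remains open.

\section{Mathematical Preliminaries}
\label{sec:prelim}

All spaces have the homotopy type of CW complexes. Throughout the paper
$\ell \geq 2$ is a fixed integer, which bounds the degrees we care about.

\subsection{Acyclic Maps}

We call a connected space {\em $\pi$-finite} if its homotopy groups are all
finite and only finitely many are non-zero. The integral homology groups of
such a space are finite in positive degrees, and they have no $p$-torsion
if the prime $p$ does not divide the order of any homotopy group.

A connected space $\Phi$ is {\em $\ell$-acyclic} if $\HH_i(\Phi;\Z) = 0$
for $1 \leq i \leq \ell$, and {\em $\ell$-acyclic mod $p$} if
$\HH_i(\Phi;\FF_p) = 0$ in the same range. A map between connected spaces
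is $\ell$-acyclic (mod $p$) if its homotopy fiber is.

\begin{lemma}
\label{lem:acyclic}
Let $f: Y' \rightarrow Y$ be a map between connected spaces.
\begin{enumerate}
\item
If $f$ is $\ell$-acyclic, then $\pi_1(f)$ is surjective with perfect
kernel, and $\HH_i(Y';{\mathcal L}) \rightarrow \HH_i(Y;{\mathcal L})$ is
an isomorphism for $i \leq \ell$ and every local system ${\mathcal L}$ on
$Y$. If $f$ is $\ell$-acyclic mod $p$, then it induces isomorphisms on
$\HH_i(\cdot\,;\FF_p)$ for $i \leq \ell$.
\item
A composition of maps which are $\ell$-acyclic (mod $p$) is
$\ell$-acyclic (mod $p$).
\item
If $f$ induces isomorphisms on $\pi_1$, and on
$\HH_i(\cdot\,;{\mathcal L})$ for $i \leq \ell$ and every local system
${\mathcal L}$ on $Y$, then $f$ is $\ell$-connected.
\end{enumerate}
\end{lemma}

\begin{proof}{Proof:}
In (1), the kernel of $\pi_1(f)$ is a quotient of the fundamental group of
the fiber, which is perfect. The statements on homology hold because rows
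$1,\ldots,\ell$ of the Serre spectral sequence vanish. For (2), the fiber
of $f_2 f_1$ maps to the fiber of $f_2$ with the same homotopy fiber as
$f_1$, and (1) applies. Part (3) is the relative Hurewicz theorem for the
universal covers.
\end{proof}

\subsection{Twisted Eilenberg-MacLane Spaces}
\label{subsec:twisted}

If a group $\Gamma$ acts on a space $\Phi$, we write $\Phi_{h\Gamma}$ for
the Borel construction. It fibers over $B\Gamma$ with fiber $\Phi$. We use
the standard model of $K(I,j)$ which is a topological abelian group
depending additively and functorially on the abelian group $I$.

Let $I$ be a $\Gamma$-module, let $j \geq 2$, and let $Y$ be a connected
space with a map to $B\Gamma$. A class $u \in \HH^j(Y;I)$ is represented by
a map $Y \rightarrow K(I,j)_{h\Gamma}$ over $B\Gamma$ (see
\cite[Chapter VI]{GJ}). We denote by $Y\langle u \rangle \rightarrow Y$ the
homotopy pullback along this map of the zero section
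$B\Gamma \rightarrow K(I,j)_{h\Gamma}$. It has the following standard
properties.

\begin{itemize}
\item[(T1)]
Its homotopy fiber is $K(I,j-1)$, and the boundary map
$\pi_j(Y) \rightarrow I$ is given by evaluating $u$.
\item[(T2)]
The construction commutes with pullback. If $u = 0$, then
$Y\langle u \rangle$ is the pullback of
$K(I,j-1)_{h\Gamma} \rightarrow B\Gamma$, which has a section. Hence a map
$h$ into $Y$ with $h^*u = 0$ lifts, up to homotopy, to
$Y\langle u \rangle$.
\end{itemize}

\subsection{Polynomial Functors}

Let $\Lambda$ be a commutative ring, and let $F$ be a functor from finite
$\Lambda$-modules to $\FF_p$-vector spaces. We call $F$ {\em reduced} if
$F(0) = 0$. For finite modules $P,P'$, the assignment $[f] \mapsto F(f)$
extends linearly to the group algebra $\FF_p[\Hom(P,P')]$ of the additive
group $\Hom(P,P')$. Let $\aug$ be the augmentation ideal of this algebra.
Following Eilenberg and MacLane \cite{EM}, we say that $F$ has
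{\em degree at most $s$} if this linear map vanishes on $\aug^{s+1}$ for
all $P,P'$.

\begin{lemma}
\label{lem:degree}
For $j,s \geq 1$, the functor $P \mapsto \HH_s(K(P,j);\FF_p)$ is reduced
and has degree at most $s$.
\end{lemma}

\begin{proof}{Proof:}
It is clearly reduced. The linear maps from $\HH_*(K(P,j);\FF_p)$ to
$\HH_*(K(P',j);\FF_p)$ form an algebra under convolution, which is defined
using the diagonal of $K(P,j)$ and the addition of $K(P',j)$. The map
$(f+f')_*$ is the convolution of $f_*$ and $f'_*$, so $[f] \mapsto f_*$ is
a homomorphism of algebras. Elements of $\aug$ are sent to maps which
vanish on $\HH_0$. A convolution of $s+1$ such maps vanishes on $\HH_s$,
because a tensor product of $s+1$ classes of positive degree has degree at
least $s+1$.
\end{proof}

\section{Acyclic Pairs}
\label{sec:pairs}

The auxiliary spaces used in the recursion come from the following data.

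\begin{definition}
\label{def:pair}
Let $N \geq 1$. An {\em $N$-pair} $(A,V)$ consists of a finite group $A$
and a finite $A$-module $V$ with $NV = 0$, together with a marked $A$-fixed
vector $v \in V$ of order $N$. The pair is {\em $\ell$-acyclic} (mod $p$)
if the space
\[
K(J \otimes V, j)_{hA}
\]
is $\ell$-acyclic (mod $p$) for every $j \geq 1$ and every finite abelian
group $J$ with $NJ = 0$. Here $A$ acts trivially on $J$.

An {\em action} of a group $\Gamma$ on the pair is an action of $\Gamma$ on
$A$ by automorphisms, together with an extension of the $A$-module
structure of $V$ to $A \rtimes \Gamma$ which fixes $v$.
\end{definition}

Taking $J = 0$ we see that $BA$ is $\ell$-acyclic (mod $p$) if the pair is.
Also, $v$ generates a direct summand $\Z/N$ of the abelian group $V$, so
the map $J \rightarrow J \otimes V$, $x \mapsto x \otimes v$, is injective.

\subsection{Pairs which are Acyclic Modulo a Prime}
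\label{subsec:local}

For a prime $p$ we set $r = 1$ if $p > \ell+1$, and $r = \ell+1$ otherwise.
We write $q = q_p = p^r$. In both cases $r(p-1) > \ell$.

Fix $a \geq 1$. Let $\Lambda$ be the reduction modulo $p^a$ of the ring of
integers in the unramified extension of $\Q_p$ of degree $r$. It is free
over $\Z/p^a$, and $\Lambda/p\Lambda = \FF_q$. Let
$T \subset \Lambda^\times$ be the image of the group of $(q-1)$-st roots of
unity. It maps isomorphically onto $\FF_q^\times$. In the next two lemmas,
$F$ is a reduced functor of degree at most $\ell$ from finite
$\Lambda$-modules to $\FF_p$-vector spaces, and tensor products are taken
over $\Lambda$.

\begin{lemma}
\label{lem:average}
For all $f,f' \in \Hom(P,P')$ we have
$\sum_{t \in T} F(f' + tf) = -F(f')$.
\end{lemma}

\begin{proof}{Proof:}
The group $T$ acts on $\Hom(P,P')$ by scalar multiplication, and hence on
the group algebra. Let $\tau$ be a generator of $T$ and $\bar\tau$ its
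image in $\FF_q$. For $s \geq 1$ the space $\aug^s/\aug^{s+1}$ is a
quotient of the $s$-th tensor power over $\FF_p$ of the $\FF_q$-vector
space $\aug/\aug^2 = \Hom(P,P')/p\,\Hom(P,P')$. So each eigenvalue of
$\tau$ on it has the form $\bar\tau^{\,e}$, where $e$ is a sum of $s$
powers of $p$.

Suppose that $q-1$ divides $e$. We reduce the exponents modulo $r$, and
repeatedly replace $p$ equal powers of $p$ by the next power. This does not
increase the number of terms or change $e$ modulo $q-1$. It ends with a
non-zero sum $\sum_{i<r} c_i p^i$ with $0 \leq c_i \leq p-1$, which is
divisible by $q-1$ only if every $c_i$ equals $p-1$. Hence
$s \geq r(p-1) > \ell$.

It follows that $\tau$ fixes no non-zero element of $\aug/\aug^{\ell+1}$.
The $T$-invariant element $\sum_{t} ([tf] - [0])$ therefore lies in
$\aug^{\ell+1}$, and so does its product with $[f']$. Applying $F$ gives
$\sum_t F(f'+tf) = (q-1)F(f') = -F(f')$.
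\end{proof}

Let $V_0 = \Lambda v \oplus \Lambda w$ be free of rank two, and let
$A_0 \cong \Lambda \rtimes T$ be the group of automorphisms
\[
v \mapsto v, \qquad w \mapsto tw + \lambda v
\qquad (t \in T,\ \lambda \in \Lambda).
\]

\begin{lemma}
\label{lem:vanishing}
For every $k \geq 1$ and every finite $\Lambda$-module $P$,
\[
\HH_i\bigl(A_0^k; F(V_0^{\otimes k} \otimes P)\bigr) = 0
\quad \mbox{for } i < k.
\]
Here the $k$ factors of $A_0^k$ act on the $k$ copies of $V_0$.
\end{lemma}

\begin{proof}{Proof:}
First let $k = 1$, and let $c$ be the projection of $F(V_0 \otimes P)$ onto
its $A_0$-coinvariants. For $x \in V_0$ let
$\iota_x : P \rightarrow V_0 \otimes P$ be the map $y \mapsto x \otimes y$.
Then $c \circ F(\iota_x)$ depends only on the $A_0$-orbit of $x$, and the
vectors $tw$ and $v + tw$ ($t \in T$) all lie in the orbit of $w$. Lemma
\ref{lem:average} with $f = \iota_w$ and $f' = 0$ gives
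$c \circ F(\iota_w) = 0$. The same lemma with $f = \iota_w$ and
$f' = \iota_v$ then gives $c \circ F(\iota_v) = 0$.

Now let $f'$ and $f$ be the projections of $V_0 \otimes P$ onto
$v \otimes P$ and $w \otimes P$. Each map $f' + tf$ is the action of an
element of $A_0$, so Lemma \ref{lem:average} gives $c = c \circ F(f')$.
Since $f'$ factors through $\iota_v$, we get $c = 0$.

For $k > 1$ we use induction on $k$, for all $F$ simultaneously. The
functors
\[
F_b(P) = \HH_b(A_0; F(V_0 \otimes P))
\]
are again reduced of degree at most $\ell$, because
$f \mapsto \id \otimes f$ is additive and $\HH_b(A_0;\cdot)$ is linear on
morphisms. We have just shown that $F_0 = 0$. The Hochschild-Serre spectral
sequence converging to the groups in the statement has
\[
E^2_{e,b} =
\HH_e\bigl(A_0^{k-1}; F_b(V_0^{\otimes (k-1)} \otimes P)\bigr).
\]
This vanishes unless $b \geq 1$ and $e \geq k-1$.
\end{proof}

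From now on $d = \ell+3$, and $S$ is the alternating group on $d$ letters.
It is perfect and doubly transitive.

\begin{proposition}
\label{prop:local}
For each prime $p$ there is a finite abelian group $\Theta_p$ of exponent
dividing $q_p - 1$, with an action of $S$ whose coinvariants vanish, such
that the following holds. For every $a \geq 1$ there is a $p^a$-pair
$(A,V)$ with an action of $S$, such that
\begin{enumerate}
\item
the pair is $\ell$-acyclic mod $p$;
\item
there is an $S$-equivariant surjection $A \rightarrow \Theta_p$ whose
kernel is a $p$-group.
\end{enumerate}
\end{proposition}

\begin{proof}{Proof:}
Let $A_1 = A_0^{\ell+1}$ and $V_1 = V_0^{\otimes(\ell+1)}$, with marked
vector $v_1 = v^{\otimes(\ell+1)}$. Let $J$ be finite with $p^aJ = 0$, let
$j \geq 1$, and put $K_1 = K(J \otimes_\Z V_1,j)_{hA_1}$.

We first show that $K_1$ is $\ell$-acyclic mod $p$. For
$1 \leq s \leq \ell$ the group $\HH_s(A_0;\FF_p)$ consists of the
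$T$-coinvariants of $\HH_s(K(\Lambda,1);\FF_p)$. These vanish by Lemma
\ref{lem:degree} and Lemma \ref{lem:average} with $f = \id$, $f' = 0$. So
$BA_1$ is $\ell$-acyclic mod $p$. Next,
$J \otimes_\Z V_1 = V_1 \otimes_\Lambda (\Lambda \otimes_\Z J)$, so Lemmas
\ref{lem:degree} and \ref{lem:vanishing} give
\[
\HH_i\bigl(A_1; \HH_s(K(J \otimes_\Z V_1,j);\FF_p)\bigr) = 0
\quad \mbox{for } i \leq \ell,\ 1 \leq s \leq \ell .
\]
The claim follows from the Serre spectral sequence of
$K_1 \rightarrow BA_1$.

The group $A_1$ maps onto $T_1 = (\FF_q^\times)^{\ell+1}$ with kernel a
$p$-group. Let $\Theta_p$ be the kernel of the multiplication map
$T_1^d \rightarrow T_1$, and let $A \subset A_1^d$ be the preimage of
$\Theta_p$. Let $V = V_1^{\oplus d}$, with marked vector
$(v_1,\ldots,v_1)$. The group $S$ acts by permuting the factors, and (2) is
clear.

The group $\Theta_p$ is generated by the elements $\theta_{ij}(t)$ having
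$t$ in position $i$, $t^{-1}$ in position $j$, and $1$ elsewhere. By double
transitivity, the class of $\theta_{ij}(t)$ in the coinvariants does not
depend on $(i,j)$. The relation
$\theta_{12}(t)\theta_{23}(t) = \theta_{13}(t)$ shows that this class is
trivial.

Finally, $K(J \otimes V,j)_{hA}$ is a regular covering of $K_1^d$ with deck
group $T_1$. The algebra $\FF_q[T_1]$ is the direct sum of the characters
$\chi : T_1 \rightarrow \FF_q^\times$. So by the K\"unneth formula the
homology of this covering with coefficients in $\FF_q$ is
\[
\bigoplus_{\chi} \HH_*(K_1;\chi)^{\otimes d}.
\]
If $\chi \neq 1$ then $\HH_0(K_1;\chi) = 0$, and the summand vanishes in
degrees less than $d$. The summand with $\chi = 1$ vanishes in degrees
$1,\ldots,\ell$. This proves (1).
\end{proof}

\subsection{Lowering a Homotopy Group}

We now describe one step of the recursion.

\begin{proposition}
\label{prop:lower}
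Let $Y$ be a $\pi$-finite space with fundamental group $\Gamma$, and
suppose that $N\pi_i(Y) = 0$ for all $i \geq 2$. Suppose that $Y$ is not
aspherical, and let $j \geq 2$ be minimal with $\pi_j(Y) \neq 0$. Let
$(A,V)$ be an $N$-pair with an action of $\Gamma$. Put
$\hat\Gamma = A \rtimes \Gamma$, and let $\hat Y$ be the homotopy pullback
of $Y \rightarrow B\Gamma$ to $B\hat\Gamma$. Then there are a $\pi$-finite
space $Y'$ and a map $Y' \rightarrow \hat Y$ with the following properties.
\begin{enumerate}
\item
$\pi_j(Y') = 0$, and $\pi_i(Y') = \pi_i(Y)$ for all $i \geq 2$ other than
$j-1$ and $j$. Moreover, $N\pi_i(Y') = 0$ for all $i \geq 2$.
\item
The map $\pi_1(Y') \rightarrow \hat\Gamma$ is surjective, and its kernel is
an abelian group killed by $N$.
\item
If $(A,V)$ is $\ell$-acyclic (mod $p$), then so is the map
$Y' \rightarrow Y$.
\item
Let $D$ be a finite group and $h : BD \rightarrow \hat Y$ a map such that
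the induced homomorphism $D \rightarrow \Gamma$ is injective. Then $h$
lifts to $Y'$ up to homotopy.
\end{enumerate}
\end{proposition}

\begin{proof}{Proof:}
Let $M = \pi_j(Y)$, and let $J$ be the coinduced $\Gamma$-module consisting
of all functions $\Gamma \rightarrow M$. The universal cover $\tilde Y$ is
$(j-1)$-connected, so Shapiro's lemma gives
\[
\HH^j(Y;J) \cong \HH^j(\tilde Y;M) \cong \Hom(M,M).
\]
Let $u \in \HH^j(Y;J)$ correspond to the identity of $M$. Evaluating $u$
gives a homomorphism $M \rightarrow J$. It is injective, because its
composition with evaluation at $1 \in \Gamma$ is the identity.

Let $I = J \otimes V$, with the diagonal action of $\hat\Gamma$. Let
$\hat u \in \HH^j(\hat Y;I)$ be the image of the pullback of $u$ under the
equivariant injection $x \mapsto x \otimes v$. We define
$Y' = \hat Y\langle \hat u \rangle$.

The space $\hat Y$ has fundamental group $\hat\Gamma$ and the same higher
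homotopy groups as $Y$. By (T1), the map $Y' \rightarrow \hat Y$ induces
isomorphisms on $\pi_i$ for $i \neq j-1,j$, and there is an exact sequence
\[
0 \rightarrow \pi_j(Y') \rightarrow M \rightarrow I \rightarrow
\pi_{j-1}(Y') \rightarrow \pi_{j-1}(\hat Y) \rightarrow 1
\]
in which $M \rightarrow I$ is injective. This proves (1) and (2).

The homotopy fiber of $\hat Y \rightarrow Y$ is $BA$, and $\hat u$ vanishes
on it because $u$ is pulled back from $Y$. By (T2), the homotopy fiber of
$Y' \rightarrow Y$ is $K(J \otimes V,j-1)_{hA}$, where $A$ acts trivially
on $J$. This proves (3).

In (4), the restriction of $J$ to the subgroup $D$ is again coinduced from
the trivial group, so $\HH^j(D;J) = 0$. The class $h^*\hat u$ is the image
of an element of this group. So it is zero, and (T2) applies.
\end{proof}

At most $j-1$ consecutive applications of Proposition \ref{prop:lower}
remove all homotopy in degrees $2,\ldots,j$, and they do not affect the
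higher degrees. Hence, if $\pi_i(Y) = 0$ for $i > k$, we reach an
aspherical space after at most $k^2$ applications. This number does not
depend on the orders of the homotopy groups, a fact which we use in the
proof of Proposition \ref{prop:global}.

\begin{example}
Let $p > \ell+1$ and $Y = K(\Z/p,2)$, and use the $p$-pair $(A_1,V_1)$ from
the proof of Proposition \ref{prop:local}, with $\Lambda = \FF_p$. Then
$Y'$ is the classifying space of the solvable group
$(V_1/\FF_p v_1) \rtimes A_1$. It has the same mod $p$ homology as
$K(\Z/p,2)$ in degrees at most $\ell$. However, at the primes dividing
$p-1$ it has the homology of $T_1$. So we have introduced unwanted homology
at other primes, and the next subsection deals with this.
\end{example}

\subsection{Pairs which are Acyclic over the Integers}

\begin{proposition}
\label{prop:global}
For every $N \geq 1$ there is an $\ell$-acyclic $N$-pair.
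\end{proposition}

The difficulty is that killing homology at a prime $p$ requires copies of
$\Theta_p$, which create homology at other primes. We therefore put all the
copies that will ever be needed, for a suitable finite set of primes, into
one perfect group $\Delta$ at the start. After that, each prime can be
treated separately.

\begin{proof}{Proof of Proposition \ref{prop:global}:}
Let $\Sigma$ be the set of primes not exceeding
$\max(N,d,(\ell+1)^{\ell+1})$. By the choice of $q_p$, every prime divisor
of $q_p - 1$ with $p \in \Sigma$ lies in $\Sigma$. Let $k = \ell^2$, and
put
\[
\Delta = \Bigl(\prod_{p \in \Sigma} \Theta_p^{k+1}\Bigr) \rtimes S,
\qquad
\Delta_p = \Delta/\Theta_p^{k+1}.
\]
These groups are perfect, since $S$ is perfect and the $\Theta_p$ have no
coinvariants. All prime divisors of $|\Delta|$ lie in $\Sigma$. In Steps 1
and 2 we fix $p \in \Sigma$.

\noindent
{\em Step 1.}
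We construct a $\pi$-finite space $Z_p$ which is $\ell$-acyclic mod $p$,
whose fundamental group is an extension of $\Delta_p$ by a $p$-group, and
whose higher homotopy groups are $p$-groups which vanish in degrees
$\geq \ell$.

Start with $Z^1 = B\Delta_p$. Suppose that $i \geq 2$, and that $Z^{i-1}$
is $\pi$-finite with no $p$-local homology in degrees $1,\ldots,i-1$. Let
$M$ be the $p$-part of $\HH_i(Z^{i-1};\Z)$. Choose a map
$Z^{i-1} \rightarrow K(M,i)$ inducing the projection onto $M$ on $\HH_i$,
and let $Z^i$ be its homotopy fiber. This map is an isomorphism on
$p$-local homology in degrees at most $i$. Moreover, $K(M,i)$ is simply
connected and $\HH_{i+1}(K(M,i);\Z) = 0$. So the Serre exact sequence shows
that $Z^i$ has no $p$-local homology in degrees $1,\ldots,i$. The only
homotopy group which changes in passing from $Z^{i-1}$ to $Z^i$ is
$\pi_{i-1}$, which is extended by $M$. We take $Z_p = Z^\ell$.

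\noindent
{\em Step 2.}
Choose $a \geq 1$ so that $p^a$ kills the higher homotopy groups of $Z_p$
and is divisible by the $p$-part of $N$. Let $(A_p,V_p)$ be the $p^a$-pair
given by Proposition \ref{prop:local}. Starting from $Z_p$, apply
Proposition \ref{prop:lower} with this pair $k$ times, always letting the
fundamental group act through its quotient $S$. If an aspherical space
$B\Gamma$ is reached early, then each remaining step simply replaces
$\Gamma$ by $A_p \rtimes \Gamma$. Every step gives a map which is
$\ell$-acyclic mod $p$. So we end with the classifying space of a finite
group $H_p$, and $BH_p$ is $\ell$-acyclic mod $p$.

By part (2) of Propositions \ref{prop:local} and \ref{prop:lower}, the
fundamental group after $i$ steps maps onto $\Theta_p^i \rtimes \Delta_p$
with kernel a $p$-group. Hence
\[
G_p = A_p \rtimes H_p
\]
maps onto $\Theta_p^{k+1} \rtimes \Delta_p = \Delta$ with kernel a
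$p$-group. The group $G_p$ acts on $V_p$, with $H_p$ acting through $S$. If
$J$ is finite and $p^aJ = 0$, then $K(J \otimes V_p,j)_{hG_p}$ fibers over
$BH_p$ with fiber $K(J \otimes V_p,j)_{hA_p}$. So $(G_p,V_p)$ is a
$p^a$-pair which is $\ell$-acyclic mod $p$.

\noindent
{\em Step 3.}
Let $A$ be the fiber product of the groups $G_p$, $p \in \Sigma$, over
$\Delta$. Each projection $A \rightarrow G_p$ is surjective with kernel of
order prime to $p$, and all prime divisors of $|A|$ lie in $\Sigma$. Let
$V = \bigoplus_{p \in \Sigma} V_p/NV_p$. The marked vector of $V_p$
generates a direct summand $\Z/p^a$, so the sum of the marked vectors has
order $N$ in $V$. Thus $(A,V)$ is an $N$-pair.

Let $J$ be finite with $NJ = 0$, and let $J_p$ be its $p$-part. For
$p \in \Sigma$, the homotopy fiber of
\[
K(J \otimes V,j)_{hA} \longrightarrow K(J_p \otimes V_p,j)_{hG_p}
\]
is $\pi$-finite with homotopy groups of order prime to $p$. So the source
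is $\ell$-acyclic mod $p$ by Step 2. The same is true for
$p \not\in \Sigma$, since then its own homotopy groups have order prime to
$p$. Its integral homology groups in positive degrees are finite, so it is
$\ell$-acyclic.
\end{proof}

\section{Finite Groups Associated to a Space}
\label{sec:models}

The following definition lists the group theoretic input to the geometric
construction.

\begin{definition}
\label{def:model}
An {\em $\ell$-model} of a connected space $Y$ consists of a finite group
$G$, a subgroup $D = H \times C \subset G$ with $C = \langle g \rangle$
cyclic and non-trivial, and $\ell$-acyclic maps
\[
\phi : BH \rightarrow Y, \qquad \psi : BG \rightarrow Y \times BC,
\]
such that
\begin{itemize}
\item[(M1)]
the restriction of $\psi$ to $BD = BH \times BC$ is homotopic to
$\phi \times \id$;
\item[(M2)]
the kernel of the induced surjection $G \rightarrow \pi_1(Y)$ is the normal
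closure of $g$.
\end{itemize}
\end{definition}

\begin{proposition}
\label{prop:model}
Every $\pi$-finite space $Y$ has an $\ell$-model.
\end{proposition}

The group $H$ comes directly from Section \ref{sec:pairs}. The point is to
satisfy (M2) while $g$ commutes with $H$. For this we take two copies of
$BH$ over $Y$, let $g$ exchange them, and embed $H$ diagonally. The
resulting space is not aspherical, so we lower its homotopy groups as well.
At each step we send $g$ to a normal generator of the new auxiliary group.

\begin{proof}{Proof of Proposition \ref{prop:model}:}
Choose an $\ell$-acyclic $N_0$-pair by Proposition \ref{prop:global}, where
$N_0$ kills the higher homotopy groups of $Y$. Applying Proposition
\ref{prop:lower} repeatedly, with trivial actions on the pair, we obtain a
finite group $H$ and an $\ell$-acyclic map $\phi : BH \rightarrow Y$. We
may assume that $\phi$ is a fibration, and we denote its fiber by $\Phi$.

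The space $BH \times_Y BH$ is $\pi$-finite. Let $N$ kill its higher
homotopy groups, and let $(A,V)$ be an $\ell$-acyclic $N$-pair. The group
$A$ is perfect, so it is the normal closure of a single element $\alpha$.
Indeed, the quotient of $A$ by the intersection of its maximal normal
subgroups is a product of non-abelian simple groups. An element which is
non-trivial in each factor lies in no maximal normal subgroup.

Let $C = \langle g \rangle$ be a cyclic group whose order is an even
multiple of the order of $\alpha$, and let $D = H \times C$. Let $g$ act on
$BH \times_Y BH$ by exchanging the factors, and put
\[
Y_1 = (BH \times_Y BH)_{hC}.
\]
This is a $\pi$-finite space whose higher homotopy groups are killed by
$N$. The natural map $Y_1 \rightarrow Y \times BC$ has fiber
$\Phi \times \Phi$, so it is $\ell$-acyclic. The diagonal gives a map
$h_1 : BD \rightarrow Y_1$ lying over $\phi \times \id$.

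We will construct $\ell$-acyclic maps $Y_{i+1} \rightarrow Y_i$ and lifts
$h_{i+1} : BD \rightarrow Y_{i+1}$ of $h_i$, such that for every $i$:
\begin{itemize}
\item[(a)]
$h_i$ is injective on $\pi_1$;
\item[(b)]
the kernel of $\pi_1(Y_i) \rightarrow \pi_1(Y)$ is the normal closure of
$h_i(g)$.
\end{itemize}

Consider first $i = 1$. The composition of $h_1$ with
$Y_1 \rightarrow (BH \times BH)_{hC}$ induces the diagonal embedding
$H \times C \rightarrow (H \times H) \rtimes C$, which gives (a). The fiber
of $Y_1 \rightarrow Y$ is $(\Phi \times \Phi)_{hC}$. So the kernel in (b)
is the image of $(\Pi \times \Pi) \rtimes C$, where $\Pi = \pi_1(\Phi)$.
Modulo the normal closure of $g$, the elements $(x,1)$ and $(1,x)$ of this
group become equal, so the image of $\Pi \times \Pi$ becomes abelian. Since
$\Pi$ is perfect, this image is trivial, which gives (b).

Now suppose that $Y_i$ is not aspherical, and let $\Gamma = \pi_1(Y_i)$.
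Apply Proposition \ref{prop:lower} to $Y_i$ and $(A,V)$, with $\Gamma$
acting trivially, to obtain $Y_{i+1} \rightarrow Y_i \times BA$. Consider
the map $BD \rightarrow Y_i \times BA$ whose first component is $h_i$, and
whose second component is induced by the homomorphism which is trivial on
$H$ and sends $g$ to $\alpha$. By (a) and Proposition
\ref{prop:lower} (4), it lifts to a map
$h_{i+1} : BD \rightarrow Y_{i+1}$. Property (a) is inherited from $h_i$.

To check (b), let $R$ be the normal closure of $h_{i+1}(g)$ in
$\Gamma' = \pi_1(Y_{i+1})$, and let $K$ be the kernel of
$\Gamma' \rightarrow \Gamma$. By (b) for $Y_i$, it suffices to show that
$K \subset R$. The image of $R$ in $\Gamma \times A$ is the normal closure
of $(h_i(g),\alpha)$, so it contains the commutators $(1,[x,\alpha])$ for
all $x \in A$. In the quotient of $A$ by the normal closure of the elements
$[x,\alpha]$, the normal generator $\alpha$ is central. This quotient is
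therefore cyclic and perfect, hence trivial. So the image of $R$ contains
$1 \times A$.

It follows that $K$ has the same image in $\Gamma'/R$ as the kernel of
$\Gamma' \rightarrow \Gamma \times A$, which is abelian by Proposition
\ref{prop:lower} (2). But $K$ is perfect, because
$Y_{i+1} \rightarrow Y_i$ is $\ell$-acyclic. Hence $K \subset R$.

After finitely many steps $Y_i$ is the classifying space of a finite group
$G$, and $h_i$ identifies $D$ with a subgroup of $G$. Let $\psi$ be the
composition $BG \rightarrow Y_1 \rightarrow Y \times BC$. It is
$\ell$-acyclic by Lemma \ref{lem:acyclic} (2). Property (M1) holds because
$h_i$ lifts $h_1$, and (M2) is (b).
\end{proof}

\section{Geometric Preliminaries}
\label{sec:geo_prelim}

We write $\TT = \CC^\times$, so that $B\TT = \CP$.

\subsection{Linear Sections}

We use the following Lefschetz theorem for quasi-projective varieties.

\begin{theorem}
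\label{the:lefschetz}
Let $U$ be a smooth connected locally closed subvariety of a complex
projective space, and let $1 \leq n \leq \dim U$. If $X$ is the
intersection of $U$ with a general linear subspace of codimension
$\dim U - n$, then the inclusion $X \rightarrow U$ is $n$-connected.
\end{theorem}

\begin{proof}{Proof:}
This is proved in \cite[Part II, Sections 1.1 and 1.2]{GM}.
\end{proof}

\begin{corollary}
\label{cor:section}
Let $n \geq 1$ and let $Q$ be an irreducible projective variety of
dimension at least $n$. Let $U \subset Q$ be a non-empty smooth Zariski
open subset whose complement has codimension greater than $n$. Then $U$
contains a smooth projective variety $X$ of dimension $n$ whose inclusion
is $n$-connected.
\end{corollary}

\begin{proof}{Proof:}
A general $n$-dimensional linear section of $Q$ misses $Q \setminus U$, and
it is smooth by Bertini's theorem. Now apply Theorem \ref{the:lefschetz}.
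\end{proof}

\subsection{Weighted Blow-ups}
\label{subsec:blowup}

Let $W = W_0 \oplus W_1 \oplus \cdots \oplus W_m$ be a direct sum of
non-zero complex vector spaces, and let $F = \PP(W_0) \subset \PP(W)$. The
open set $\Omega = \{[w] \mid w_0 \neq 0\}$ is the total space of the
vector bundle $\bigoplus_{a \geq 1} {\mathcal O}(1) \otimes W_a$ over $F$.
Give weight $a$ to the fiber coordinates on the $a$-th summand, and let
${\mathcal I}_e$ be the ideal sheaf generated by the monomials of weight at
least $e$. The weighted blow-up of $\Omega$ along $F$ is
$\tilde\Omega = {\rm Proj} \bigoplus_{e \geq 0} {\mathcal I}_e$.
Explicitly,
\[
\tilde\Omega =
\{(y,s) \in W \times \CC \mid y_0 \neq 0,\ (y_1,\ldots,y_m) \neq 0\}
\,/\,(\TT \times \TT),
\]
where the action is
\begin{equation}
\label{eqn:action}
(\mu,\lambda) \cdot (y_0,y_1,\ldots,y_m,s) =
(\lambda y_0,\lambda\mu y_1,\ldots,\lambda\mu^m y_m,\mu^{-1}s).
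\end{equation}
The map to $\Omega$ sends $(y,s)$ to $[y_0 : sy_1 : \cdots : s^m y_m]$. It
is an isomorphism over $\Omega \setminus F$, and the preimage of $F$ is the
irreducible divisor $\{s = 0\}$.

The algebra $\bigoplus_e {\mathcal I}_e$ is finitely generated, so some
Veronese subalgebra is generated in degree one. Hence $\tilde\Omega$ is the
ordinary blow-up of ${\mathcal I} = {\mathcal I}_e$ for a suitable $e > 0$.
The zero set of ${\mathcal I}$ is $F$, which is closed in $\PP(W)$. So we
may regard ${\mathcal I}$ as an ideal sheaf on all of $\PP(W)$.

\section{Construction of the Projective Variety}
\label{sec:main}

We can now turn an $\ell$-model into a variety.

\begin{proposition}
\label{prop:variety}
Suppose that the connected space $Y$ has an $\ell$-model. Then there exist
an irreducible projective variety $Q$ of dimension greater than $\ell$, a
smooth Zariski open subset $U \subset Q$ whose complement has codimension
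greater than $\ell$, and an $\ell$-connected map
$f : U \rightarrow Y \times B\TT \times B\TT$.
\end{proposition}

\begin{proof}{Proof:}
We use the notation of Definition \ref{def:model}. Let $m$ be the order of
$g$, let $\zeta$ be a primitive $m$-th root of unity, and let $k = \ell+1$.

\noindent
{\em Step 1. The variety $Q$.}
Let $W_0 = \CC[H]^{k}$, regarded as a representation of $D$ on which $C$
acts trivially, and let
\[
W = {\rm Ind}_D^G W_0 \oplus \CC[G]^{k}.
\]
The subspace $W_0$ of the first summand has a $D$-stable complement in $W$,
namely the sum of its other translates and of $\CC[G]^k$. Write this
complement as $W_1 \oplus \cdots \oplus W_m$, where $g$ acts on $W_a$ by
$\zeta^a$. Each $W_a$ is $D$-stable and has dimension at least $k$. We use
the notation of Section \ref{subsec:blowup} for this decomposition.

The subspaces $\gamma F$, $\gamma \in G/D$, are pairwise disjoint, and the
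ideal ${\mathcal I}$ is $D$-invariant. Let $Z$ be the blow-up of $\PP(W)$
along the $G$-invariant ideal $\prod_{\gamma \in G/D} \gamma{\mathcal I}$.
It is an irreducible projective variety on which $G$ acts, and over a
neighborhood of $F$ it coincides with $\tilde\Omega$. We let $Q = Z/G$.
This is an irreducible projective variety of dimension
$\dim W - 1 > \ell$.

\noindent
{\em Step 2. The open set $U$.}
Let $Z^\circ \subset \PP(W)$ be the set of points with trivial stabilizer
in $G$. It misses each $\gamma F$, so we may regard it as an open subset of
$Z$. Let $F' \subset F$ be the set of points with trivial stabilizer in
$H$. Put
\[
W^\circ = \{w \neq 0 \mid [w] \in Z^\circ\}, \qquad
W' = \{y \mid y_0 \neq 0,\ [y_0] \in F',\ y_1 \neq 0\}.
\]
No non-trivial element of a finite group acts as a scalar in the regular
representation. So each of $W^\circ$ and $W'$ is the complement in $W$ of
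finitely many linear subspaces of codimension at least $k$. In particular,
both are $2\ell$-connected.

The group $H \times \TT \times \TT$ acts freely on $W'$, where the torus
acts as in (\ref{eqn:action}). Let
\[
E = W'/(\TT \times \TT), \qquad L = (W' \times \CC)/(\TT \times \TT).
\]
Then $L$ is a smooth open subset of $\tilde\Omega$, and it is the total
space of a line bundle over $E$, with zero section $\{s = 0\}$. The group
$H$ acts freely on $E$. The element $g$ sends $(y,s)$ to
$(y_0,\zeta y_1,\ldots,\zeta^m y_m,s)$, which is equivalent to
$(y,\zeta s)$. Thus $g$ acts trivially on $E$, and by the scalar $\zeta$ on
the fibers of $L$.

Choose a $D$-invariant open neighborhood of $F$ in $\Omega$, in the
classical topology, whose translates by the elements of $G/D$ are pairwise
disjoint. Inside its preimage in $L$ choose a $D$-invariant open disc
bundle ${\mathcal N}$ around $E$. Then ${\mathcal N}$ is an open subset of
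$Z$ with pairwise disjoint translates. Since $D$ acts freely on
$L \setminus E$, we have ${\mathcal N} \setminus E \subset Z^\circ$. Hence
\[
Z' = Z^\circ \cup \bigcup_{\gamma \in G/D} \gamma E
   = Z^\circ \cup \bigcup_{\gamma \in G/D} \gamma {\mathcal N}
\]
is constructible and open in the classical topology, and therefore Zariski
open. By the description of $W^\circ$ and $W'$, the complement of $Z^\circ$
in $\PP(W)$ and the complement of $E$ in $\{s = 0\}$ have codimension at
least $k$. So $Z \setminus Z'$ has codimension at least $k$ in $Z$.

Let $U = Z'/G \subset Q$. Its complement has codimension at least
$k > \ell$. It is the union of the two open sets
\[
U_1 = Z^\circ/G, \qquad U_2 = {\mathcal N}/D,
\]
whose intersection is $U_{12} = ({\mathcal N} \setminus E)/D$. The set
$U_1$ is smooth. The set $U_2$ is a disc bundle over $E/H$, with fiber
coordinate $s^m$, so it is smooth too. Thus $U$ is smooth.

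\noindent
{\em Step 3. The homotopy types of the pieces.}
We have $U_1 = W^\circ/(G \times \TT)$. The set $U_2$ retracts onto
$E/H = W'/(H \times \TT \times \TT)$. The inclusion of $U_{12}$ in
$(L \setminus E)/D$ is a homotopy equivalence, and normalizing $s = 1$
identifies the latter space with $W'/(D \times \TT)$. These three quotient
maps are principal bundles with $2\ell$-connected total spaces. So their
classifying maps, which are the upper vertical arrows in the following
diagram, are $(2\ell+1)$-connected.
\[
\begin{array}{ccccc}
U_1 & \longleftarrow & U_{12} & \longrightarrow & U_2 \\
\Big\downarrow & & \Big\downarrow & & \Big\downarrow \\
BG \times B\TT & \longleftarrow & BH \times BC \times B\TT &
\longrightarrow & BH \times B\TT \times B\TT \\
\Big\downarrow\vcenter{\rlap{$\psi \times \id$}} & &
\Big\downarrow\vcenter{\rlap{$\phi \times \id$}} & &
\Big\downarrow\vcenter{\rlap{$\phi \times \id$}} \\
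Y \times BC \times B\TT & = & Y \times BC \times B\TT &
\longrightarrow & Y \times B\TT \times B\TT
\end{array}
\]
In the two lower rows, the arrows pointing right are induced by the
homomorphism $C \rightarrow \TT$, $g \mapsto \zeta$.

The diagram commutes up to homotopy. For the upper left square, this holds
because the $(G \times \TT)$-bundle on $U_1$ restricts on $U_{12}$ to the
bundle induced from the $(D \times \TT)$-bundle. For the upper right
square, the projection
$W'/(D \times \TT) \rightarrow W'/(H \times \TT \times \TT)$ is induced by
the identity of $W'$, and $g$ acts on $W'$ as
$(\mu,\lambda) = (\zeta,1)$. The lower left square commutes by (M1), and
the lower right square commutes by definition.

\noindent
{\em Step 4. The map $f$.}
The diagram gives maps from $U_1$ and $U_2$ to
$Y \times B\TT \times B\TT$ whose restrictions to $U_{12}$ are homotopic.
Since $U$ is the homotopy pushout of the top row, there is a map
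$f : U \rightarrow Y \times B\TT \times B\TT$ which restricts to these two
maps up to homotopy.

The fundamental groups of $U_1$, $U_{12}$ and $U_2$ are $G$, $H \times C$
and $H$. By van Kampen's theorem, $\pi_1(U)$ is the quotient of $G$ by the
normal closure of $g$. By (M2), $f$ induces an isomorphism on $\pi_1$.

Now take homology with coefficients in a local system on
$Y \times B\TT \times B\TT$, pulled back to the other spaces. By Lemma
\ref{lem:acyclic} (1), all the vertical arrows of the diagram induce
isomorphisms in degrees at most $\ell$. Hence so does
$U_{12} \rightarrow U_1$, and by excision
\[
\HH_i(U,U_2) = \HH_i(U_1,U_{12}) = 0 \quad \mbox{for } i \leq \ell .
\]
For $i \leq \ell$, consider
\[
\HH_i(U_2) \longrightarrow \HH_i(U) \stackrel{f_*}{\longrightarrow}
\HH_i(Y \times B\TT \times B\TT).
\]
The first map is surjective. The composition is induced by the right column
of the diagram, so it is an isomorphism. Therefore $f_*$ is an isomorphism.
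By Lemma \ref{lem:acyclic} (3), $f$ is $\ell$-connected.
\end{proof}

\begin{theorem}
\label{the:main}
Let $Y$ be a connected CW complex with finite homotopy groups, and let
$n \geq 2$. Then there exist a smooth complex projective variety $X$ of
dimension $n$ and an $n$-connected map
$X \rightarrow Y \times \CP \times \CP$.
\end{theorem}

\begin{proof}{Proof:}
Let $Y \rightarrow Y_0$ be the Postnikov section which kills the homotopy
groups in degrees greater than $2n$. The space $Y_0$ is $\pi$-finite. Take
$\ell = n$. Propositions \ref{prop:model} and \ref{prop:variety}, together
with Corollary \ref{cor:section}, give a smooth projective $n$-fold $X$ and
$n$-connected maps
\[
X \longrightarrow U \longrightarrow Y_0 \times \CP \times \CP .
\]
The map $Y \rightarrow Y_0$ is $(2n+1)$-connected, and $X$ has real
dimension $2n$. So the composition lifts to $Y \times \CP \times \CP$, and
the lift is again $n$-connected.
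\end{proof}

\begin{corollary}
\label{cor:groups}
Let $n \geq 3$, let $\pi$ be a finite group, and let $M_2,\ldots,M_{n-1}$
be finite $\pi$-modules. Then there is a smooth complex projective $n$-fold
$X$ with $\pi_1(X) \cong \pi$ and with isomorphisms of $\pi$-modules
\[
\pi_2(X) \cong M_2 \oplus \Z^2, \qquad
\pi_i(X) \cong M_i \quad \mbox{for } 3 \leq i \leq n-1 .
\]
\end{corollary}

\begin{proof}{Proof:}
Apply Theorem \ref{the:main} to $Y = (\prod_i K(M_i,i))_{h\pi}$.
\end{proof}

\begin{corollary}
\label{cor:retract}
Let $K$ be a simply connected finite CW complex whose reduced integral
homology is finite, and let $n \geq \max(2,\dim K)$. Then $K$ is a homotopy
retract of a simply connected smooth complex projective $n$-fold.
\end{corollary}

\begin{proof}{Proof:}
The homotopy groups of $K$ are finite, by Serre's form of the Hurewicz
theorem. Theorem \ref{the:main} gives a simply connected $X$ and an
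$n$-connected map $X \rightarrow K \times \CP \times \CP$. Since
$\dim K \leq n$, the inclusion of $K$ in the target lifts to $X$ up to
homotopy.
\end{proof}

Thus every non-zero Massey product or cohomology operation which occurs in
such a complex also occurs in a simply connected projective manifold.

\section{Scope and Further Questions}
\label{sec:further}

Theorem \ref{the:main} concerns degrees below the middle dimension, and
spaces $Y$ whose homotopy groups are finite. It does not address the
rational part of the realization problem. Two further questions are left
open.

First, for $n \geq 3$ our varieties have second Betti number two. One class
comes from the hyperplane bundle of $\PP(W)$, and the other from the
divisor $E/H$ along which the fundamental group is cut down. For aspherical
$Y$ the Godeaux-Serre construction needs only one factor $\CP$. We do not
know whether one factor suffices in general.

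Second, our construction is very large. Each application of Proposition
\ref{prop:lower} uses a module whose rank is at least the order of the
current fundamental group, so the order of $G$ grows like a tower of
exponentials in the number of steps. It would be interesting to know how
small the degree of $X$ can be made for a given $Y$ and $n$.

\end{document}
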